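\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\so}{\sigma^\circ}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Noncollapsing for anisotropic mean convex flows]{Noncollapsing and optimal regularity for the anisotropic mean curvature flow of mean convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

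\begin{abstract}
We study mean convex sets moving by anisotropic mean curvature, for any smooth, even, elliptic surface tension and any smooth, even mobility. In $\R^3$ we prove that the flow is noncollapsed through all singularities and that its arrival time is of class $C^{1,1}$. The estimate is local and scale invariant, and it holds for every continuous viscosity solution. In $\R^4$ we show that both statements are false. As consequences in $\R^3$, no energy is lost at singularities, and the energies of the thresholding scheme converge uniformly in time. The proof uses no monotonicity formula.

\medskip
\noindent\textbf{MSC 2020}: 53E10, 35B65 (primary), 35D40, 35J70, 65M12 (secondary)
\end{abstract}

\maketitle

\section{Introduction}

An interface whose energy density depends on its orientation relaxes by anisotropic mean curvature flow,
\begin{equation}\label{flow}
V=-\mu(\nu)H_\sigma,\qquad H_\sigma=\Div D\sigma(\nu).
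\end{equation}
This is a weighted gradient flow of $P_\sigma(E)=\int_{\partial^*E}\sigma(\nu)\,d\Hc^{n-1}$, $E\subset\R^n$. Throughout, the surface tension $\sigma$ and the mobility $\mu$ are even, $1$-homogeneous, and smooth and positive on $\R^n\setminus\{0\}$, and $D^2\sigma(p)$ is positive definite on $p^\perp$. If $H_\sigma>0$ initially, the sets shrink. They are then the superlevel sets $K_t=\{u\ge t\}$ of the \emph{arrival time} $u$, a viscosity solution \cite{CGG,ES} of
\begin{equation}\label{pde}
-a(Du):D^2u=1,\qquad a(p)\coloneqq\mu(p)D^2\sigma(p).
\end{equation}

Fuchs and Laux \cite{FL} approximate these flows by the thresholding scheme of Merriman, Bence and Osher. For a large class of kernels they prove that the energy $e_h(t)$ of the scheme with time step $h$ satisfies
\begin{equation}\label{FLthm}
\lim_{h\downarrow0}\int_0^\infty e_h(t)\,dt=\int_0^\infty P_\sigma(K_t)\,dt .
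\end{equation}
The corresponding results for the Almgren--Taylor--Wang scheme are due to De Philippis and Laux \cite{DL} and to Chambolle and Novaga \cite{CN}. These theorems pass through singularities, but do not control the geometry near them. For the isotropic flow such control comes from one scale invariant estimate, noncollapsing. Our main result is that in $\R^3$ this estimate holds for every $\sigma$ and $\mu$.

\begin{theorem}\label{main}
Let $u$ be a continuous viscosity solution of \eqref{pde} in $B_4\subset\R^3$ with $\osc u\le M$. Then $u\in C^{1,1}(B_2)$, $u$ is smooth outside $S\coloneqq\{Du=0\}$, and
\[
\|Du\|_{C^{0,1}(B_2)}\le C_1,\qquad |D^ku|\le C_k|Du|^{2-k}\quad\text{in }B_2\setminus S,\ k\ge2 .
\]
The constants $C_k$ depend only on $k,\sigma,\mu$ and $M$.
\end{theorem}

The next statement covers the flow of any bounded strictly mean convex domain, and of finite intersections of such domains.

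\begin{theorem}\label{closed}
Let $E_0\subset\R^3$ be open and bounded, and let $u\in C(\overline{E_0})$ solve \eqref{pde} in $E_0$ with $u=0$ on $\partial E_0$. Let $\tau>0$.
\begin{enumerate}[label=(\roman*)]
\item The flow is noncollapsed: there is $\alpha>0$ such that every $x\in K_\tau\setminus S$ is touched by two balls of radius $\alpha/H_\sigma(x)$, one inside and one outside $K_{u(x)}$.
\item There is $\eps=\eps(\sigma,\mu)>0$ such that $S\cap K_\tau$ has upper Minkowski dimension at most $2-\eps$, and the set $u(S\cap K_\tau)$ of singular times at most $1-\eps/2$. At all other times $t\ge\tau$ the surface $\partial K_t$ is smooth.
\item For every $t>0$,
\[
P_\sigma(K_t)=\int_t^\infty\!\!\int_{\partial K_s}\frac{V^2}{\mu(\nu)}\,d\Hc^2\,ds .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{mbo}
Let a kernel and a set $E_0\subset\R^3$ be as in \cite[Theorem 5.4]{FL}, and let the kernel induce $\sigma$ and $\mu$ as above. Then $e_h(t)\to P_\sigma(K_t)$ uniformly for $t\in(0,\infty)$.
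\end{corollary}

The isotropic flow is noncollapsed in every dimension. For anisotropic flows the restriction to $\R^3$ is necessary.

\begin{theorem}\label{counter}
There are a surface tension $\sigma$ on $\R^4$ and, for $\mu=|\cdot|$, a continuous viscosity solution of \eqref{pde} near $0\in\R^4$ that is not of class $C^{1,\beta}$ for any $\beta>3/4$. The flow is smooth for $t<u(0)$, but it is not noncollapsed for any $\alpha>0$.
\end{theorem}

For $\sigma=\mu=|\cdot|$, noncollapsing goes back to White \cite{W1,W2} and, in the form (i), to Sheng and Wang \cite{SW}. Andrews \cite{And} found a proof by a two-point maximum principle, on which Haslhofer and Kleiner \cite{HK} based a new treatment of the theory. Colding and Minicozzi \cite{CM} proved that the arrival time is twice differentiable with bounded Hessian, and (iii) is due to Metzger and Schulze \cite{MS}. These proofs use Huisken's monotonicity formula or the rotation invariance of the equation. For general $\sigma$ there is no such formula even for stationary surfaces \cite{All}. Recent work on the anisotropic problem includes an Allard theorem by De Rosa, Firester and Tsiamis \cite{DFT}, and the construction of unit density Brakke flows by Antonini, De Rosa, Morini and Stuvard \cite{ADMS}. The latter leaves room for sudden drops of the energy. Whether these occur for mean convex sets was left open in \cite{CN}, and (iii) excludes them for smooth anisotropies in $\R^3$. We do not know whether (ii) holds with $\eps=1$, as it does in the isotropic case.

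Our overall strategy is White's \cite{W1}: holes in thin flows expand, thin flows split into two sheets, and the distance between the sheets solves a heat equation in the limit. The new ingredient is the substitute for tangent flows. Where the flow is slow, the distance to a \emph{later} set almost calibrates the \emph{present} one. Together with outward minimality this yields a stability inequality that needs no regularity, and from it a Liouville theorem. The field $D\sigma(D\dist)$ also underlies the weak formulation of Chambolle, Morini and Ponsiglione \cite{CMP}.

Section~\ref{sec:prop} establishes outward minimality and constructs the calibrations. Section~\ref{sec:limit} contains the Liouville theorem. In Section~\ref{sec:flat} we state two local regularity theorems, whose proofs are postponed to Section~\ref{sec:proofs}. Section~\ref{sec:nc} proves Theorems~\ref{main} and~\ref{closed} and Corollary~\ref{mbo}. Section~\ref{sec:ex} contains examples and the proof of Theorem~\ref{counter}.

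\section{Properties of the arrival time}\label{sec:prop}

Until Section~\ref{sec:ex} we work in $\R^3$ and write $x=(x',x_3)$. A constant is \emph{universal} if it depends only on $\sigma$ and $\mu$. We rotate coordinates freely, since the rotated copies of $(\sigma,\mu)$ form a compact family. Let $\so$ be the dual norm of $\sigma$ and $W_r(x)=\{\so(\cdot-x)<r\}$. We use that $a$ is even and $0$-homogeneous, that $a(p)p=0$, that $\so(D\sigma)=\sigma(D\so)=1$, and that
\begin{equation}\label{ell}
\sigma(\nu)-D\sigma(e)\cdot\nu\ge c|\nu-e|^2\qquad\text{for }|\nu|=|e|=1.
\end{equation}
Surface integrals are taken with respect to $\Hc^2$, and $\nu$ is the outer normal. Classical parabolic theory is used as in \cite{Lie}. A graph $x_3=f(x',t)$, with either orientation, solves \eqref{flow} if
\begin{equation}\label{graph}
f_t=A(Df):D^2f,\qquad A(q)\coloneqq(a_{ik}(-q,1))_{i,k\le2}.
\end{equation}

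\begin{definition}
A function $u\in C(\Omega)$ is a \emph{solution} if $-a(p):D^2\varphi(x)\le1$ (respectively $\ge1$) whenever a smooth $\varphi$ touches $u$ at $x$ from above (respectively below). Here $p=D\varphi(x)$ if this vector is nonzero. Otherwise the inequality is required for some $p\ne0$. We call $u\in C(\Omega)$ a \emph{solution below level $T$} if it is a solution in $\{u<T\}$. We write $K_t=\{u\ge t\}$ and $U_t=\{u<t\}$.
\end{definition}

\subsection{Comparison}

A relatively closed set $\Zc\subset\Omega\times I$, with time slices $Z_t$, is a \emph{subflow} if $\Phi_t\le a(p):D^2\Phi$ at every local minimum of $\Phi|_\Zc$, for all smooth $\Phi$. Here $p=D\Phi$, with the same convention if $D\Phi=0$. The following facts are standard.

\begin{lemma}\label{sub}
\begin{enumerate}[label=(\alph*)]
\item If $u$ is a solution below level $T$, its hypograph $\{t\le u\}$ and epigraph $\{t\ge u\}$ are subflows for $t<T$. Kuratowski limits of subflows are subflows.
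\item If $\Phi_t>a(p):D^2\Phi$ (for all $p$ where $D\Phi=0$) on the part of a subflow in a compact cylinder, then the minimum of $\Phi$ over this part is attained on the parabolic boundary. In particular, if $Z_s$ misses $B_\rho(x)\subset\Omega$, then for $t>s$ the set $Z_t$ misses the concentric ball of radius $(\rho^2-C(t-s))^{1/2}$.
\item Let $\Gamma$ be the connected graph of a smooth static solution $g$ of \eqref{graph}. Suppose that near $\Gamma$ a subflow lies on one side of $\Gamma$ at all times. If $Z_t$ meets $\Gamma$, then $\Gamma\subset Z_s$ for all $s\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Approximate a strict minimum of $\Phi$ on the hypograph by minima of $\Phi+k^{-1}e^{k(t-u)}$, $k\to\infty$. At such a point, with minimal value $c$, we have $\Phi_t=-e^{k(t-u)}$, and $t-k^{-1}\log(k(c-\Phi))$ touches $u$ from above. Since $a(p)p=0$, this gives the inequality. The epigraph is symmetric. Limits are handled by the stability of strict minima.

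(b) Add $\eps/(t_1-t)$ to $\Phi$, where $t_1$ is slightly larger than the final time. For balls take $\Phi=|\cdot-x|^2+Ct$.

(c) Say $\Zc$ lies below $\Gamma$. The upper envelope $h\le0$ of $x_3-g(x')$ on $\Zc$, truncated from below at a small negative constant, is a viscosity subsolution of $h_t\le A(Dg+Dh):D^2h+C|Dh|$ for test functions with $|Dh|\le1$. Hopf's barriers can be taken with small gradient, so the usual proof of the strong maximum principle applies.
\end{proof}

\subsection{Outward minimality}

The next property is well known for closed flows \cite{W1,CN}. We need it for local solutions.

\begin{lemma}\label{om}
Let $u$ be a solution below level $T$ in $\Omega$ and let $t<T$. Then $K_t$ has locally finite perimeter, and $P_\sigma(K_t;O)\le P_\sigma(F;O)$ if $O\Subset\Omega$ is open, $F\supset K_t$ and $F\setminus K_t\Subset O$. For Lipschitz $\psi\ge0$ with compact support in $\Omega$,
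\begin{equation}\label{OM}
\int_{\partial^*K_t}\psi\,\sigma(\nu)\le\int_{U_t}\sigma(D\psi)\,dx .
\end{equation}
If $B_{2r}(x)\subset\Omega$, then
\begin{equation}\label{dens}
P_\sigma(K_t;B_r(x))\le Cr^2,\qquad\text{and}\qquad |U_t\cap B_r(x)|\ge cr^3\ \text{ if }x\in U_t .
\end{equation}
\end{lemma}

\begin{proof}
We may take $O$ smooth. Let $G$ minimize $P_\sigma$ subject to $K_t\cap O\subset G\subset O$, and let $Z$ be the support of $\chi_G\,dx$. The first two claims follow if $Z\subset K_t$.

Suppose that $\Phi|_Z$ has a local minimum at $y\in U_t$ and $D\Phi(y)\neq0$. Then
\begin{equation}\label{barrier}
a(D\Phi):D^2\Phi\ge0\quad\text{at }y.
\end{equation}
Otherwise we make the minimum strict and remove from $G$ the part of $\{\Phi<\Phi(y)+\eps\}$ near $y$. This piece has positive volume, and $\Div D\sigma(D\Phi)<0$ on it. By the divergence theorem its removal lowers $P_\sigma$, which is impossible.

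Assume $\min_Zu<t$, and let $(x,y)$ minimize $u(x)+k|x-y|^4$ over $y\in Z$ and $x$ in a compact neighborhood of $Z$. For large $k$ both points lie in $U_t$. If $x=y$, then a function with vanishing gradient and Hessian touches $u$ from below, which is impossible. If $x\ne y$, then \cite[Theorem 3.2]{CIL} and \eqref{barrier} give $p\neq0$ and matrices $X\le Y$ with $a(p):X\ge0$ and $a(p):Y\le-1$. This is a contradiction, so $Z\subset K_t$.

Taking $F=K_t\cup\{\psi>s\}$ and integrating in $s$ gives \eqref{OM}, and hence the perimeter bound. For $x\in U_t$ the function $m(r)=|U_t\cap B_r(x)|$ is positive. By \eqref{OM} and the isoperimetric inequality it satisfies $m^{2/3}\le Cm'$, which proves the volume bound.
\end{proof}

\subsection{Calibration by later sets}

\begin{lemma}\label{cal}
Let $u$ be a solution in $\Omega$, let $Q\subset\Omega$ be compact, and let $g$ be smooth with $0<g'\le\lambda$. Put
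\[
\gamma(x)\coloneqq\min\{\so(x-y)-g(u(y)):y\in K_\tau\cap Q\}.
\]
Let $O\subset U_\tau$ be open, and assume that for $x\in O$ all minimizers $y$ lie in $\Int Q\cap\{u>\tau\}$. Then in $O$ the function $\gamma$ is locally semiconcave, $\sigma(D\gamma)=1$ a.e., and $z=D\sigma(D\gamma)$ satisfies $\Div z\le C\lambda$ in distributions.
\end{lemma}

\begin{proof}
The first two claims hold because $\gamma$ is a minimum of cones with vertices outside $O$. Let $\gamma$ be twice differentiable at $x\in O$, with minimizer $y$. For small $\xi$,
\[
g(u(y+\xi))\le\so(x-y)-\gamma(x+\xi),
\]
with equality at $\xi=0$. Since $a(p)p=0$, the subsolution property gives $a(D\gamma):D^2\gamma\le\lambda$ at $x$. Thus $D^2\sigma(D\gamma):D^2\gamma\le C\lambda$ a.e.

Let $F$ be smooth and convex with $F=\sigma$ on $\{\sigma\ge1/2\}$, and let $\gamma_\eps$ be a mollification of $\gamma$. The functions $\Div DF(D\gamma_\eps)$ are locally bounded above and converge a.e.\ to $D^2\sigma(D\gamma):D^2\gamma$. Fatou's lemma finishes the proof.
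\end{proof}

The bounds $\so(z)\le1$ and $\Div z\le C\lambda$ survive mollification. We will integrate by parts on $U_s$ with $s<\tau$, whose closure lies in $U_\tau$. For smooth $z$ the formula is
\begin{equation}\label{GG}
\int_{\partial^*K_s}\psi\,z\cdot\nu=-\int_{U_s}(z\cdot D\psi+\psi\Div z)\,dx .
\end{equation}
A first application is a clearing-out lemma.

\begin{lemma}\label{clear}
If $u$ is a solution in $W_{7r}(x)$ and $u(x)\ge s+2r^2$, then
\[
|U_s\cap W_{r/2}(x)|\le Cr\,P_\sigma(K_s;W_{5r}(x)).
\]
\end{lemma}

\begin{proof}
Normalize $x=0$, $r=1$, $s=-1$. Take $\tau=0$, $Q=\overline{W_6}$ and $g=2\tanh$. Then $-2<\gamma\le\so-1$. So $h\coloneqq-\gamma-\so/2$ is less than $2$, it is positive on $W_{1/2}$, and $\{h\ge0\}$ is a compact subset of $W_4\cap\{\gamma<0\}$. At points of the latter set every minimizer has $u(y)>0$ and $\so(y)<6$. Hence Lemma~\ref{cal} gives $\Div z\le C_0$ in $U_0\cap W_4\cap\{\gamma<0\}$.

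Let $\psi=e^{2C_0h_+}-1$. Since $-z\cdot Dh=1+z\cdot D\so/2\ge1/2$, we have $-z\cdot D\psi-C_0\psi\ge C_0$ on $\{h>0\}$. Now \eqref{GG} gives $C_0|U_{-1}\cap W_{1/2}|\le e^{4C_0}P_\sigma(K_{-1};W_4)$.
\end{proof}

\section{Limit flows}\label{sec:limit}

\subsection{Compactness}

\begin{definition}
Let $u_j$ be solutions on open sets exhausting $\Omega$, with associated sets $K^j_t$ and $U^j_t$. Suppose that their hypographs and epigraphs converge in the Kuratowski sense to $\Kc$ and $\Lc$ in $\Omega\times\R$. We call $(\Kc,\Lc)$ a \emph{limit flow} and denote its slices by $K_t$ and $L_t$. It is \emph{entire} if $\Omega=\R^3$.
\end{definition}

The sets $K_t$ decrease, the sets $L_t$ increase, and $K_t\cup L_t=\Omega$. Kuratowski convergence is compact and metrizable. Hence every sequence of solutions has a limit flow along a subsequence, and limits of translations and parabolic dilations of limit flows are limit flows. A \emph{blow-up} at $X$ is a limit of magnifications about $X$ with factors tending to infinity. It is entire.

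\begin{lemma}\label{inner}
Let $(\Kc,\Lc)$ be a limit flow and $s<t$.
\begin{enumerate}[label=(\alph*)]
\item $|K_t\setminus K^j_s|\to0$ locally. Every compact subset of $\Int K_t$ lies in $K^j_s$ for large $j$. In particular $L_s\cap\Int K_t=\emptyset$.
\item If the volume and the perimeter of $K^j_s$ tend to zero locally in an open set $O$, then $K_t\cap O=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{dens} we may assume that $U^j_s\to F$ in $L^1_{\rm loc}$ and that the perimeter measures converge to a Radon measure $\omega$. For $y\in K_t$ and small $r$, Lemma~\ref{clear} gives
\[
|F\cap W_{r/2}(y)|\le Cr\,\omega(W_{6r}(y)).
\]
This proves (b). For a.e.\ $y$ the right-hand side is $O(r^4)$, so $|F\cap K_t|=0$. The remaining claims follow from the volume bound in \eqref{dens}.
\end{proof}

\begin{lemma}\label{persist}
In an entire limit flow, if one $L_s$ misses $\{\alpha<x_3<\beta\}$, then every $L_t$ does.
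\end{lemma}

\begin{proof}
We may assume that the set is $\{|x_3|<\rho\}$ with $\rho<\infty$. By Lemma~\ref{sub}(b), $L_t$ misses $\{|x_3|<\rho/2\}$ for $t<s+c\rho^2$. For these times $\Lc\cap\{x_3>0\}$ is a subflow on its own. Comparison with arbitrarily large balls keeps it in $\{x_3\ge\rho\}$. The lower part is symmetric, and we iterate.
\end{proof}

\subsection{Flows that do not disappear are static}

A \emph{slab} is a set $\{\alpha\le x\cdot e\le\beta\}$ with $|e|=1$, $\beta\in\R$ and $-\infty\le\alpha\le\beta$. Planes and half-spaces are included.

\begin{theorem}\label{liou}
Let $(\Kc,\Lc)$ be an entire limit flow with $Z\coloneqq\bigcap_tK_t\ne\emptyset$. Then $K_t=Z$ for all $t$, and $Z$ is a slab or $\R^3$.
\end{theorem}

\begin{proof}
Assume $Z\neq\R^3$. Let $d$ be the $\so$-distance to $Z$, and $z=D\sigma(Dd)$ a.e.\ in $Z^c$.

\emph{Step 1: Calibrations.} Choose $T_j\to\infty$ so slowly that the hypographs of $u_j-T_j$ converge to $Z\times\R$. By Lemma~\ref{inner}(a), $V_j\coloneqq U^j_{T_j-1}$ converges to $Z^c$ in $L^1_{\rm loc}(\R^3)$.

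Fix $\lambda,R>0$. Define $\gamma_j$ as in Lemma~\ref{cal}, with $\tau=T_j$, $g(t)=\lambda\tanh(t-T_j)$ and a sufficiently large ball $Q$. Then $\gamma_j\to d-\lambda$ uniformly on $B_R$. Competitors $y$ with $u_j(y)=T_j$ or $y\in\partial Q$ give values at least $d-o(1)$. So for large $j$ the lemma applies in $U^j_{T_j}\cap B_R$. The $\gamma_j$ are uniformly semiconcave on compact subsets of $Z^c\cap B_R$, hence $D\gamma_j\to Dd$ a.e.\ there.

Now let $\lambda\to0$ and $R=R_j\to\infty$ slowly, and mollify. We obtain smooth fields $z_j$ near $\overline{V_j}\cap B_{R_j}$ with
\[
\so(z_j)\le1,\qquad\Div z_j\le\lambda_j\to0,\qquad z_j\to z\ \text{ in }L^1_{\rm loc}(Z^c).
\]

\emph{Step 2: Stability.} Let $s\le T_j-1$, and let $\psi\ge0$ be Lipschitz with compact support. Define
\[
\mathcal D_j^s(\psi)\coloneqq\int_{U^j_s}\psi\,(\lambda_j-\Div z_j)\,dx+\int_{\partial^*K^j_s}\psi\,(\sigma(\nu)-z_j\cdot\nu).
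\]
Both integrands are nonnegative. By \eqref{GG},
\begin{equation}\label{deficit}
\mathcal D_j^s(\psi)=\int_{\partial^*K^j_s}\psi\,\sigma(\nu)+\int_{U^j_s}(z_j\cdot D\psi+\lambda_j\psi)\,dx .
\end{equation}
We insert \eqref{OM}. Since $\sigma(D\psi)+z_j\cdot D\psi\ge0$, we may then enlarge $U^j_s$ to $V_j$. Therefore
\begin{equation}\label{stab}
\limsup_{j\to\infty}\sup_{s\le T_j-1}\mathcal D^s_j(\psi)\le\mathcal Q(\psi)\coloneqq\int_{Z^c}(\sigma(D\psi)+z\cdot D\psi)\,dx .
\end{equation}

\emph{Step 3: Logarithmic cutoff.} Let $\ell>0$ and let $\eta$ be a standard cutoff for $B_R$ in $B_{2R}$. Use \eqref{deficit} with $s=T_j-1$ and $\psi=\eta(\ell-d)_+$. By \eqref{dens} we get $-\int_{Z^c}z\cdot D\psi\le C\ell R^2$ in the limit. Since $z\cdot Dd=1$, this gives
\begin{equation}\label{mink}
|\{0<d<\ell\}\cap B_R|\le C\ell R^2 .
\end{equation}
We now argue as for stable minimal surfaces \cite{FS}. Let $\eta_R$ be $2-\log|x|/\log R$, truncated to $[0,1]$, and let $\psi_R=(\ell\eta_R-d)_+$. Where $\psi_R>0$, the integrand of $\mathcal Q(\psi_R)$ is
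\[
\sigma(Dd-\ell D\eta_R)-\sigma(Dd)+D\sigma(Dd)\cdot\ell D\eta_R\le C\ell^2|D\eta_R|^2 .
\]
Summing \eqref{mink} over dyadic annuli yields $\mathcal Q(\psi_R)\le C\ell^3/\log R$. Any given $\psi$ lies below $\psi_R$ if we choose first $\ell$ and then $R$ large. So \eqref{stab} improves to
\begin{equation}\label{zero}
\sup_{s\le T_j-1}\mathcal D^s_j(\psi)\to0\qquad\text{for every }\psi .
\end{equation}

\emph{Step 4: $Z$ is a slab.} By \eqref{zero} with $s=T_j-1$ we have $\Div z_j\to0$ in $L^1_{\rm loc}(Z^c)$. Thus $\Div z=0$. As $\sigma(Dd)=1$, the function $d$ is a critical point in $Z^c$ of the uniformly convex functional $\int\sigma(Dd)^2$. It is $C^{1,\alpha}$ by De Giorgi--Nash, and then smooth because $Dd\ne0$.

Write $B=D^2\sigma(Dd)$ and $N=D^2d$. Differentiating $\sigma(Dd)=1$ gives $Nz=0$, so $(z\cdot D)z=BNz=0$. Taking the divergence gives $0=\tr(BNBN)=|B^{1/2}NB^{1/2}|^2$. So the form $N$ vanishes on $(Dd)^\perp$. Since $Nz=0$ and $z\cdot Dd=1$, we get $N=0$. On each component of $Z^c$ the function $d$ is therefore affine and positive, and it vanishes on the boundary. Each component is a half-space, and $Z$ is a slab.

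\emph{Step 5: The flow is static.} Fix $s$ and a component of $Z^c$, say $H=\{x_3>0\}$. There $z=\xi\coloneqq D\sigma(e_3)$. For $0\le\psi\in C_c^\infty(H)$, formula \eqref{GG} and Step 4 show that $\int_{\partial^*K^j_s}\psi\,(z_j-\xi)\cdot\nu\to0$. With \eqref{zero} and \eqref{ell},
\begin{equation}\label{tilt}
\int_{\partial^*K^j_s}\psi\,|\nu-e_3|^2=2\int_{\partial^*K^j_s}\psi\,(1-\nu_3)\to0 .
\end{equation}
Hence, along a subsequence, $K^j_s\cap H$ converges in $L^1_{\rm loc}$ to $\{0<x_3<\beta\}$ for some $\beta\in[0,\infty]$. By \eqref{dens} this set misses $L_{s-1}$. By Lemma~\ref{persist} it lies in $Z$, so $\beta=0$. It follows that $\int_{\partial^*K^j_s}\psi\,\nu_3\to0$. By \eqref{tilt} the perimeter of $K^j_s$ tends to zero locally in $H$. Lemma~\ref{inner}(b) gives $K_t\cap H=\emptyset$ for $t>s$, and $s$ was arbitrary.
\end{proof}

\section{Flat and thin flows}\label{sec:flat}

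By Theorem~\ref{liou} we need to understand solutions that are close to a static half-space or a static plane. We state the results here and prove them in Section~\ref{sec:proofs}.

\begin{definition}
A function $u$ is \emph{$\eps$-flat} at $(x_0,t_0)$, at scale $r$ and in the unit direction $e$, if in $B_r(x_0)$
\[
u\ge t_0+r^2\ \text{ where }(x-x_0)\cdot e\le-\eps r,\qquad u\le t_0-r^2\ \text{ where }(x-x_0)\cdot e\ge\eps r .
\]
\end{definition}

\begin{theorem}\label{reg}
There is a universal $\eps_0>0$ with the following property. Let $u$ be a solution below level $1$ in $B_1$ that is $\eps_0$-flat at $(0,0)$ at scale $1$ in direction $e_3$. Then there is a smooth solution $f$ of \eqref{graph} such that $u(x)-t$ has the sign of $f(x',t)-x_3$ for $|x'|,|x_3|<1/2$ and $|t|<1/4$. All derivatives of $f$ have universal bounds, and $f_t<0$.
\end{theorem}

From now on \emph{flat} means $\eps_0$-flat.

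\begin{definition}
A solution $u$ \emph{splits} at $(x_0,t_0)$, at scale $r$ and in direction $e$, if $U_{t_0+r^2}\cap B_r(x_0)$ is a disjoint union of open sets $U^\pm$ such that the functions
\[
u^\pm\coloneqq u\ \text{ in }U^\pm,\qquad u^\pm\coloneqq t_0+r^2\ \text{ in }B_r(x_0)\setminus U^\pm
\]
are flat at $(x_0,t_0)$ at scale $r$ in the directions $\pm e$.
\end{definition}

The functions $u^\pm$ are solutions below level $t_0+r^2$, so Theorem~\ref{reg} applies to both. For $e=e_3$ it shows that in the cylinder of half the size
\begin{equation}\label{two}
K_t=\{f^-\le x_3\le f^+\},\qquad f^-<f^+,\qquad f^+_t<0<f^-_t,
\end{equation}
where $f^\pm$ solve \eqref{graph} with scale invariant estimates.

\begin{theorem}\label{sheet}
Let $u_j$ converge to an entire limit flow with $\Kc=\{x_3=0\}\times\R$. Then for large $j$, $u_j$ splits at $(0,0)$ at scale $1$ in direction $e_3$.
\end{theorem}

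A diagonal argument gives the form in which we use this theorem. Suppose that some blow-up of a limit flow at $X$ is a static plane. Then there are arbitrarily small $r>0$ such that, for all large $j$, $u_j$ splits at $X$ at scale $r$ in the direction normal to that plane.

\section{Noncollapsing}\label{sec:nc}

We first show that the sets $K_t$ cannot become thin.

\begin{lemma}\label{thin}
Let $(\Kc,\Lc)$ be a limit flow and $x\in K_{t_1}$. Suppose that $K_{t_0}$ has no interior points near $x$ for some $t_0<t_1$. Then $x\in L_t$ for all $t$. If the flow is entire, then $K_t$ is one fixed plane for all $t\le t_1$.
\end{lemma}

\begin{proof}
Fix $t_*\in(t_0,t_1)$. Then $\Lc$ contains a neighborhood of $X=(x,t_*)$. A blow-up at $X$ contains the origin at all times, and it has no interior by Lemma~\ref{inner}(a). By Theorem~\ref{liou} it is a static plane. Hence $u_j$ splits at $X$ at a small fixed scale $r$.

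Along a subsequence the functions $f_j^\pm$ in \eqref{two} converge smoothly. The two limits agree, because $K_t$ has no interior. The common limit is both nonincreasing and nondecreasing in $t$, so it defines a static graph $\Gamma\ni x$. Along a further subsequence the epigraphs of $u_j^\pm$ converge to subflows $\Lc^\pm\subset\Lc$ for $t<t_*+r^2/4$. Each of them lies on one side of $\Gamma$ and contains $\Gamma$ at time $t_*$. By Lemma~\ref{sub}(c), $(x,t)\in\Lc^+\cap\Lc^-$ for all $t\le t_*$. This proves the first claim.

Let the flow be entire, and let $Y$ be the closure of $\bigcup_tK_t$. If $T_j\to\infty$ slowly enough, the hypographs of $u_j+T_j$ converge to $Y\times\R$, and there are $x_j^\pm\in U_j^\pm$ with $x^\pm_j\to x$ and $u_j(x_j^\pm)<-T_j$. By Theorem~\ref{liou} and Lemma~\ref{inner}(a), $Y$ is a slab and $x\in\partial Y$.

Suppose that $Y$ has interior. Then $u_j+T_j$ is flat at $(x,0)$ at a fixed scale smaller than $r$. By Theorem~\ref{reg}, the part of $U^j_{-T_j}$ in a small cylinder about $x$ is connected. But it meets both $U_j^+$ and $U_j^-$, a contradiction. So $Y$ is a plane, and Lemma~\ref{sub}(c) gives $K_t=Y$ for $t\le t_1$.
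\end{proof}

\begin{theorem}\label{volume}
There is a universal $\kappa>0$, and for each $M$ a radius $r_0(M)\in(0,1)$, such that every solution in $B_4$ with $\osc u\le M$ satisfies
\[
\theta(x,r)\coloneqq r^{-3}\,|K_{u(x)-r^2}\cap B_r(x)|\ge\kappa\qquad\text{for }x\in B_3,\ r\le r_0(M).
\]
\end{theorem}

\begin{proof}
We claim that there is a universal $\kappa\in(0,1)$ such that, for every solution in $B_{r/\kappa}(x)$,
\begin{equation}\label{growth}
\theta(x,r)<\kappa\quad\Longrightarrow\quad\theta(x,2r)\le\tfrac34\,\theta(x,r).
\end{equation}
Otherwise, after rescaling, there are solutions $u_j$ in $B_j$ with $u_j(0)=0$, $\theta_j(0,1)\to0$ and $\theta_j(0,2)>\frac34\theta_j(0,1)$. A limit flow has $0\in K_0$, and $|K_{-1/2}\cap B_1|=0$ by Lemma~\ref{inner}(a). By Lemma~\ref{thin} we may assume that $K_t=\{x_3=0\}$ for $t\le0$. Theorem~\ref{sheet} then gives \eqref{two} on compact subsets of $\{t<0\}$, with $f_j^\pm\to0$ smoothly.

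The thickness $w_j=f_j^+-f_j^-$ is positive and decreasing in $t$. It solves a linear equation
\[
\partial_tw_j=A(Df_j^+):D^2w_j+b_j\cdot Dw_j,\qquad b_j\to0 .
\]
The functions $w_j/w_j(0,-1)$ are locally bounded for $t<-1$ by the Harnack inequality, and then for $t<0$ by monotonicity. A subsequence converges smoothly to some $w\ge0$ with $w(0,-1)=1$ and $A(0):D^2w=w_t\le0$ on $\R^2\times(-\infty,0)$. Nonnegative superharmonic functions on $\R^2$ are constant, so $w\equiv1$. Hence $\theta_j(0,2)/\theta_j(0,1)\to1/2$. This contradiction proves \eqref{growth}.

Next, $\theta(x,r)\ge\kappa'(M)>0$ for $x\in B_3$ and $\kappa/2\le r\le\kappa$. Indeed, normalize a sequence of counterexamples by $u_j(x_j)=0$. Lemmas~\ref{inner}(a) and~\ref{thin} then give a point that lies in every $L_t$, although $u_j\ge-M$.

Finally, let $\theta(x,r)<\kappa$ and $2^kr\in(\kappa/2,\kappa]$. Iterating \eqref{growth} gives $\kappa'(M)\le(3/4)^k$. This bounds $r$ from below.
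\end{proof}

The volume of closed sets is upper semicontinuous under Kuratowski convergence. So limits of rescalings at scales $r_j=o(r_0(M_j))$, about points of $B_2$, satisfy
\begin{equation}\label{NC}
|K_{t-r^2}\cap B_r(y)|\ge\kappa r^3\qquad\text{for all }t\in\R,\ y\in K_t,\ r>0 .
\end{equation}
This property is preserved under translations, dilations and further limits.

\begin{lemma}\label{half}
An entire limit flow with \eqref{NC}, $\Kc\ne\emptyset$ and $\bigcap_tL_t\ne\emptyset$ is a static half-space.
\end{lemma}

\begin{proof}
The closure of $\bigcup_tK_t$ is a static limit of time translates of the flow. It is not $\R^3$ by Lemma~\ref{inner}(a), so it is a slab by Theorem~\ref{liou}. Thus we may assume that $K_t\subset H\coloneqq\{x_3\le0\}$ for all $t$.

Suppose first that some $K_{t_1}$ meets $\partial H$. Then $\partial H\subset K_t$ for $t\le t_1$ by Lemma~\ref{sub}(c). Fix $\ell>1$, and suppose that there are $t_k\to-\infty$ and $y_k\in L_{t_k}\cap\{-\ell<x_3<-1/\ell\}$. Move the point $(y_k',0,t_k)$ to the origin and pass to a limit. The limit is a static slab by Theorem~\ref{liou}, and it equals $H$ by \eqref{NC}. The points $y_k$ then contradict Lemma~\ref{inner}(a). So some $L_t$ misses $\{-\ell<x_3<-1/\ell\}$, and by Lemma~\ref{persist} all of them do. As $\ell$ is arbitrary, $\Kc=H\times\R$.

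In general, shrink the flow about a point $X\in\Kc$ by factors $R\to\infty$. By the first case a subsequence converges to a static half-space with the origin on its boundary. Hence there are arbitrarily large $R$ such that $u_j$ is flat at $X$ at scale $R$ for large $j$. By Theorem~\ref{reg}, in the cylinder of radius $R/2$ the set $\Kc$ is the subgraph of a function with $|D^2f|+|f_t|\le C/R$. Let $R\to\infty$.
\end{proof}

\begin{lemma}\label{dich}
There is a universal $\Lambda$, and for each $M$ a radius $r_1(M)\in(0,1)$, with the following property. Let $u$ be a solution in $B_4$ with $\osc u\le M$, let $x\in B_2$ and $r\le r_1(M)$. Then $u$ is flat at $(x,u(x))$ at scale $r$, or $u\ge u(x)-\Lambda r^2$ in $B_r(x)$.
\end{lemma}

\begin{proof}
Otherwise, for each $j$ there are $M_j$, $u_j$, $x_j$ and $r_j\le r_0(M_j)/j$ for which both alternatives fail with $\Lambda=j$. A limit flow of $r_j^{-2}(u_j(x_j+r_j\,\cdot)-u_j(x_j))$ satisfies \eqref{NC}, $(0,0)\in\Kc\cap\Lc$ and $\bigcap_tL_t\neq\emptyset$. By Lemmas~\ref{half} and~\ref{inner}(a) it is a static half-space with $0$ on its boundary. So $u_j$ is flat at scale $r_j$ for large $j$, a contradiction.
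\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Define $S$ for now as the set of $x\in B_2$ such that $u$ is not flat at $(x,u(x))$ at any scale $r\le r_1$. By Lemma~\ref{dich},
\begin{equation}\label{onS}
|u(x)-u(y)|\le\Lambda|x-y|^2\qquad\text{for }x,y\in S,\ |x-y|<r_1 .
\end{equation}

Let $x\in B_2\setminus S$. Choose a flat scale $R\le r_1$ that exceeds half the supremum of all such scales. If $R\le r_1/2$, then $u$ is not flat at scale $2R$, and so $u\ge u(x)-4\Lambda R^2$ in $B_R(x)$. If $R>r_1/2$, the same holds with $M/r_1^2$ in place of $\Lambda$. Rescale so that $x=0$, $u(x)=0$ and $R=1$, and let $f$ be given by Theorem~\ref{reg}.

We claim that $-f_t(0,0)\ge c(\Lambda)>0$. Otherwise there is a limit flow whose graph function has $f_t\le0$ and $f_t(0,0)=0$. By the strong maximum principle this graph is static for $-1/4<t\le0$. For $t<0$ the subflow $\Lc$ lies above it, and $L_{-1/8}$ contains it. By Lemma~\ref{sub}(c) every $L_t$ contains it. This contradicts $u\ge-4\Lambda$.

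Apply the implicit function theorem to $x_3=f(x',u(x))$ and scale back. We find that $u$ is smooth in $B_{cR}(x)$, and that there
\begin{equation}\label{est}
cR\le|Du|\le CR,\qquad|D^ku|\le C_kR^{2-k}.
\end{equation}
Where $Du\ne0$, the function $u$ is flat at all small scales. So $B_{cR}(x)$ misses $S$. Therefore $S$ is relatively closed, and on $B_2\setminus S$ we have $|Du|\le C\dist(\cdot,S)$ and $|D^2u|\le C$.

Let $x\in S$ and let $y$ be close to $x$. Split the segment $[x,y]$ at its last point in $S$. Then \eqref{onS} and the gradient bound give $|u(y)-u(x)|\le C|y-x|^2$. So $Du(x)=0$, and $S=\{Du=0\}$. If a segment $[x,y]\subset B_2$ misses $S$, the Hessian bound gives $|Du(x)-Du(y)|\le C|x-y|$. If it meets $S$, the gradient bound gives the same. The remaining estimates follow from \eqref{est}.
\end{proof}

The constants in this proof depend on $M$ only when $R>r_1/2$, and then $\dist(x,S)\ge c(M)$. Hence \emph{the Lipschitz constant of $Du$ is universal on a small ball about each point of $S$}.

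\begin{proof}[Proof of Theorem~\ref{closed}]
A solution has no local minima, so $u>0$ in $E_0$. The set $K_\tau$ is compact in $E_0$, and Theorem~\ref{main} applies near it after rescaling.

(i) Outside $S$ we have $H_\sigma=1/\mu(Du)$. For $x\in K_\tau$ and $|y-x|\le c$ we have $|u(y)-u(x)-Du(x)\cdot(y-x)|\le C|y-x|^2$. This provides interior and exterior balls of radius $c|Du(x)|$.

(ii) At a.e.\ point of $S$ the function $u$ is twice differentiable with $D^2u=0$, which \eqref{pde} forbids. So $|S|=0$. By Lemma~\ref{om} and the coarea formula, adding a nonnegative test function to $u$ does not decrease $\int\sigma(Du)$. Hence $m\coloneqq-\Div D\sigma(Du)$ is a nonnegative measure. It equals $dx/\mu(Du)$ outside $S$. As $D\sigma$ is bounded,
\begin{equation}\label{m}
c\int_{B_r(x)}\frac{dy}{|Du|}\le m(B_r(x))\le Cr^2\qquad\text{if }B_{2r}(x)\subset E_0 .
\end{equation}

Let $w=1/|Du|$, and consider balls $B_r(x)$ near a point of $S$, where $Du$ has a universal Lipschitz constant $C_0$. If $|Du(x)|\ge2C_0r$, then $\sup w\le3\inf w$ on the ball. Otherwise $\inf w\ge1/(3C_0r)$, and the mean of $w$ is at most $C/r$ by \eqref{m}. In both cases the mean of $w$ is at most a universal multiple of its infimum. By Gehring's lemma \cite{Geh}, $w\in L^{1+\eps}_{\rm loc}(E_0)$ for a universal $\eps>0$.

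Since $|Du|\le C\dist(\cdot,S)$, the $\rho$-neighborhood of $S\cap K_\tau$ has volume $O(\rho^{1+\eps})$. So $S\cap K_\tau$ is covered by $O(\rho^{\eps-2})$ balls of radius $\rho$ centered on $S$. The function $u$ maps each of them into an interval of length $O(\rho^2)$. This proves (ii).

(iii) By (ii), $\Hc^2(S)=0$. So \eqref{m} gives $m(S)=0$, that is, $m=dx/\mu(Du)$. Test $m$ with $g(u)$, where $g$ is smooth and vanishes near $0$. The coarea formula gives $\int g'(t)\,m(K_t)\,dt=\int g'(t)P_\sigma(K_t)\,dt$. Hence $P_\sigma(K_t)=m(K_t)$ for a.e.\ $t>0$. The left-hand side is monotone by Lemma~\ref{om}. The right-hand side is continuous, because $Du\ne0$ a.e. So equality holds for all $t>0$. Since $|V|=1/|Du|$, this is (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mbo}]
Put $e(t)=P_\sigma(K_t)$ for $t>0$ and $e(0)=P_\sigma(E_0)$. Besides \eqref{FLthm}, it is shown in \cite[Proposition 4.6 and proofs of Theorems 5.3, 5.4]{FL} that $e_h$ is nonincreasing, that $e_h\le e(0)$, and that $\liminf e_h\ge e$ a.e. Thus $e_h\to e$ in $L^1(0,\infty)$. The function $e$ is continuous for $t>0$ by Theorem~\ref{closed}(iii). It is continuous at $0$ by $e\le e(0)$ and lower semicontinuity. Monotone functions that converge in $L^1$ to a continuous limit converge uniformly on each $[\tau,\infty)$. On $[0,\tau]$ we use $e_h(\tau)\le e_h\le e(0)$.
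\end{proof}

\section{Proofs of the theorems of Section~\ref{sec:flat}}\label{sec:proofs}

Theorem~\ref{reg} follows from an improvement of flatness in the manner of Savin \cite{Sav} and Wang \cite{Wan}. Our level sets are not known to be graphs, so we have to show that their upper and lower envelopes have the same limit.

\begin{lemma}\label{improve}
There are universal $\eps_1,\vartheta\in(0,1/4)$ with the following property. Let $u$ be a solution below level $1$ in $B_1$ with $u(0)=0$. Suppose that $u$ is $\eps$-flat at $(0,0)$ at scale $1$ in direction $e$, where $\eps\le\eps_1$. Then $u$ is $\eps/2$-flat there at scale $\vartheta$, in a direction $e'$ with $|e'-e|\le C\eps$.
\end{lemma}

\begin{proof}
Consider counterexamples $u_j$ with $\eps_j\to0$, for a $\vartheta$ that is fixed in Step 3. Rotate so that $e=e_3$. We may assume that the rotated coefficients $A_j$ converge to some $A_\infty$. For $x'\in D\coloneqq\{|x'|<1/2\}$ and $|t|<1$, and with $x_3$ ranging over $[-1/2,1/2]$, let
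\[
f_j^+(x',t)=\max\{x_3:u_j(x)\ge t\},\qquad f_j^-(x',t)=\min\{x_3:u_j(x)\le t\}.
\]
Then $-\eps_j\le f^-_j\le f_j^+\le\eps_j$, and both functions are nonincreasing in $t$. By Lemma~\ref{sub}(a), $f_j^+$ is an upper semicontinuous subsolution of \eqref{graph}, and $f_j^-$ is a lower semicontinuous supersolution.

Along a subsequence the hypographs of $f_j^+/\eps_j$ converge to that of a function $w^+$, and the epigraphs of $f_j^-/\eps_j$ converge to that of a function $w^-\le w^+$. These are a viscosity subsolution and a viscosity supersolution of $w_t=A_\infty(0):D^2w$. We show that they are equal.

\emph{Step 1: The envelopes nearly agree.} We claim that for $s<t$
\begin{equation}\label{agree}
|\{x'\in D:f_j^+(x',t)>f_j^-(x',s)\}|\le C\eps_j .
\end{equation}
Fix $\tau\in(s,t)$ and let $\xi=D\sigma(e_3)$. Take $\psi=\eta(x')\zeta(x_3)$. Here $\eta$ is a cutoff for $D$ in $\{|x'|<3/4\}$, and $\zeta$ is piecewise linear, equal to $1$ for $|x_3|\le\eps_j$ and to $0$ for $|x_3|\ge2\eps_j$. In $U^j_\tau$ we have $\zeta'\le0$, and $\sigma(-e_3)=\xi\cdot e_3$. So \eqref{ell}, \eqref{OM} and \eqref{GG} give
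\[
c\int_{\partial^*K^j_\tau}\psi\,|\nu-e_3|^2\le\int_{U^j_\tau}(\sigma(D\psi)+\xi\cdot D\psi)\,dx\le C\int\zeta|D\eta|\,dx\le C\eps_j .
\]
Above each point of the set in \eqref{agree}, the vertical line contains an interval in $U^j_\tau$ below an interval in $K^j_\tau$. By slicing, the measure of that set is at most $\int_{\partial^*K^j_\tau}\psi\,(\nu_3)_-$. This proves \eqref{agree}.

\emph{Step 2: Contact sets.} In this step we change $x'$ linearly so that $A_\infty(0)=I$. Fix $t$, a small $\tau>0$, a closed disc $D'\subset D$ and $\beta>0$. We claim that
\begin{equation}\label{hartogs}
|\{x'\in D':f_j^+(x',t-\tau)/\eps_j<w^+(x',t)-\beta\}|\to0 .
\end{equation}
Put $h_j(x')=\max_s\big(f_j^+(x',s)/\eps_j-2(s-t)^2/\tau^2\big)$. The maximum is attained with $|s-t|\le\tau$. Hence $|h_j|\le1$, $h_j\le f_j^+(\cdot,t-\tau)/\eps_j$, and in the viscosity sense
\[
A_j(\eps_jDh_j):D^2h_j\ge-4/\tau .
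\]
For large $N$, let $\Sigma_j$ be the set of maximum points of the functions $h_j-\frac N2|\cdot-y|^2$ with $y\in D'$. It lies within distance $2/\sqrt N$ of $D'$.

Suppose first that $h_j$ is semiconvex. Then $x'\mapsto x'-Dh_j/N$ is a Lipschitz map of $\Sigma_j$ onto $D'$. Its derivative $I-D^2h_j/N$ is nonnegative and has trace at most $2+4/(\tau N)+o(1)$. The area formula and the inequality of arithmetic and geometric means give
\[
|D'|\le\big(1+2/(\tau N)+o(1)\big)^2|\Sigma_j| .
\]
The general case follows by sup-convolution, because limits of contact points of the regularizations are contact points of $h_j$. Thus $\limsup_j|D'\setminus\Sigma_j|\to0$ as $N\to\infty$.

It remains to see that $h_j\ge w^+(\cdot,t)-\beta$ on $\Sigma_j$ for large $j$. Let $x'_j\in\Sigma_j$ converge to $x'$, and let the touching paraboloids converge to $P$. By the convergence of the hypographs, $P\ge w^+(\cdot,t)$. Therefore
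\[
\lim h_j(x'_j)=P(x')\ge w^+(x',t)\ge\limsup w^+(x'_j,t).
\]
This proves \eqref{hartogs}.

\emph{Step 3: Conclusion.} By symmetry, $f_j^-(\cdot,t-2\tau)/\eps_j\le w^-(\cdot,t-3\tau)+\beta$ on $D'$, outside sets of vanishing measure. Together with \eqref{agree} and \eqref{hartogs} this gives $w^+(\cdot,t)\le w^-(\cdot,t-3\tau)$ a.e. Translation is continuous in $L^1$, so $w^+\le w^-$ a.e.\ in space-time. The mean value inequalities over heat balls then give $w^+\le w^-$ everywhere.

So $f_j^\pm/\eps_j$ converge locally uniformly to one solution $w$ of the limit equation, with $|w|\le1$ and $w(0,0)=0$. Let $q=Dw(0,0)$. For a universal $\vartheta$ we have $|w-q\cdot x'|\le C\vartheta^2\le\vartheta/4$ when $|x'|\le\vartheta$ and $|t|\le\vartheta^2$. Hence for large $j$ the conclusion holds for $u_j$, with $e'$ parallel to $(-\eps_jq,1)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reg}]
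Let $|y'|<3/4$ and $|u(y)|<1/2$. Then $u$ is $16\eps_0$-flat at $(y,u(y))$ at scale $1/8$. Iterating Lemma~\ref{improve} gives a unit vector $\nu(y)$ with $|\nu(y)-e_3|\le C\eps_0$ and a universal $\alpha>0$ such that
\[
|(x-y)\cdot\nu(y)|\le C\eps_0\,\rho^{1+\alpha}\qquad\text{if }\rho\coloneqq|x-y|+|u(x)-u(y)|^{1/2}<1/8 .
\]
So each level set meets each vertical line exactly once. The resulting function $f$ has a H\"older continuous gradient, and it is a viscosity solution of the linear equation with the H\"older coefficients $A(Df)$. On small cylinders it therefore agrees with the classical solution that has the same boundary values. Schauder theory bounds all its derivatives. Finally, $f$ is strictly decreasing in $t$, so $f_t<0$ by the strong maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sheet}]
Steps 1 and 2 adapt White's expanding hole argument \cite{W1}.

\emph{Step 1: Holes expand.} We claim that there is a universal $\delta>0$ with the following property. Suppose that for each $r>1$ an entire limit flow satisfies, with some unit vector $e=e(r)$,
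\begin{equation}\label{thinr}
K_t\cap B_r\subset\{|x\cdot e|\le\delta r\}\ \text{ for }t>0,\qquad\dist(0,K_{r^2})\le\delta r .
\end{equation}
Then it is a static slab.

Suppose that $\dist(0,K_{t_0})\ge\rho\ge1$ for some $t_0>0$. Use \eqref{thinr} with $r=4\rho$, and normalize $\rho=1$, $t_0=0$, $e=e_3$. On $\Kc\cap(\overline{B_3}\times[0,1])$ we have $|x|\ge1$ and $|x_3|\le4\delta$. On this set consider
\[
\Phi=|x'|^2-Nx_3^2-5t .
\]
If $N\delta\le1/8$, then $D\Phi$ makes an angle of at most $\pi/4$ with the horizontal plane. So $a(D\Phi):D^2\Phi\le C-cN<\Phi_t$ for a large universal $N$. Now take $\delta$ so small that also $\Phi\ge|x|^2-5t-1/2$. Then $\Phi>0$ on the parabolic boundary, and hence on the whole set by Lemma~\ref{sub}(b). At $t=1$ this forces $|x|>2$.

In the original variables we have shown that $\dist(0,K_{t_0+\rho^2})\ge2\rho$. By iteration $\dist(0,K_{t_0+4^k})\ge2^k$, which contradicts \eqref{thinr}. So all $K_t$ meet $B_1$, and Theorem~\ref{liou} proves the claim.

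\emph{Step 2: All small scales.} Let $x_j\in K_1^j\cap B_3$ and $r_j\to0$. We claim that every limit of the rescalings of $u_j$ about $(x_j,1)$ at scale $r_j$ is a static slab or $\R^3$.

Call $r$ \emph{thin} if $K^j_1\cap B_r(x_j)$ lies within distance $\delta r$ of a plane through $x_j$, and $\dist(x_j,K^j_{1+r^2})\le\delta r$. Let $s_j$ be the infimum of all $s\ge r_j$ such that every $r\in[s,1]$ is thin. By hypothesis $s_j\to0$. A limit at scale $s_j$ satisfies \eqref{thinr}, so it is a static slab containing $0$. If $s_j=r_j$ along a subsequence, we are done.

Otherwise some scale in $[s_j/2,s_j]$ is not thin, so the slab is not a plane. By Lemma~\ref{inner}(a) and Theorem~\ref{reg}, the rescaled boundaries converge smoothly to its faces. Further magnification by the factors $s_j/r_j$ can then only produce a static slab or $\R^3$.

\emph{Step 3: Separation.} Let $d_j$ be the Euclidean distance to $K_1^j$. Choose $\eta_j\to0$ such that $d_j<\eta_j$ on $\{x_3=0\}\cap B_2$. For $y\notin K^j_1$, let $\mathcal N_j(y)$ be the set of unit vectors that point from a nearest point of $K_1^j$ to $y$.

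For large $j$ and all $y\in B_2$ with $0<d_j(y)<2\eta_j$, any two elements of $\mathcal N_j(y)$ have inner product at least $1/2$. Otherwise Step 2, with $r_j=d_j(y_j)$, would give a convex set and a point with two nearest points in it.

We now deform as in \cite{GS}. The set $\mathcal N_j(y)$ is upper semicontinuous in $y$. So a partition of unity gives a smooth vector field of length at most $1$ on $\{0<d_j<2\eta_j\}\cap B_2$, along which $d_j$ grows at rate at least $1/3$. Move each point with $0<d_j<\eta_j$ along this field until $d_j=\eta_j$. This defines a continuous map from $B_1\setminus K^j_1$ to $B_2\setminus\{x_3=0\}$ that fixes $\pm e_3/2$. Hence these two points lie in different components of $U^j_1\cap B_1$.

Let $U^+$ be the component of $e_3/2$, and let $U^-$ be the union of the others. For large $j$ we have $u_j\le-1$ on the two connected caps $B_1\cap\{\pm x_3\ge\eps_0\}$. So the caps lie in $U^\pm$ respectively, and $u_j^\pm$ are flat.
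\end{proof}

\section{Examples}\label{sec:ex}

\subsection{What does not carry over to anisotropic flows in $\R^3$}

For $\mu=\sigma$ the shrinking Wulff shape has arrival time $-\so(x)^2/4$. It is twice differentiable at $0$ only if $\sigma^2$ is a quadratic form. So the regularity in Theorem~\ref{main} is optimal, and the twice differentiability of \cite{CM} is lost.

Next let $\sigma=|\cdot|$ and $\mu(\nu)=2/(1+3\nu_3^2)$ for $|\nu|=1$. Then $u=-|x'|^2/2+x_3^2/4$ solves \eqref{pde}. Its level sets are hyperboloids that pinch off self-similarly through a double cone. So blow-ups of solutions need not be convex, in contrast to \cite{HS,W2}.

\subsection{A collapsing flow in $\R^4$}

We prove Theorem~\ref{counter}. The singularity is modelled on the cone $|x|=|y|$ in $\R^2\times\R^2$. Morgan \cite{Mor} showed that this cone minimizes an anisotropic perimeter. Mooney and Yang \cite{MY} found anisotropic minimal hypersurfaces that approach it more slowly than $1/\rho$, and this slow decay causes the collapse. In the isotropic case, singularities modelled on minimal cones go back to Vel\'azquez \cite{Vel}.

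\begin{proof}[Proof of Theorem~\ref{counter}]
For $(\xi,\eta)\in\R^2\times\R^2$ let
\[
\sigma(\xi,\eta)=(|\xi|^{2m}+|\eta|^{2m})^{1/(2m)}+\eps|(\xi,\eta)| .
\]
Put $\phi(p)=\sigma(pe_1,e_1)$ and $b=\phi-p\phi'>0$. The sets $\{|y|\le f(|x|,t)\}$ move by \eqref{flow} if, with $\rho=|x|$ and $p=f_\rho$,
\begin{equation}\label{rad}
f_t=-\sqrt{1+p^2}\,H_\sigma,\qquad H_\sigma=\frac{b(p)}f-\frac{\phi'(p)}\rho-\phi''(p)f_{\rho\rho}.
\end{equation}
As an equation in $x\in\R^2$ this is smooth and uniformly parabolic while $p$ and $1/f$ are bounded.

Let $q=\rho/f$ and $Q=\phi'(p)/b(p)$. Then $p=P(Q)$ for an increasing function $P$ with $P(0)=0$ and $P(1)=1$. For $\eps=0$ we have $P=Q^{1/(2m-1)}$. So we can fix $m$ large and $\eps>0$ small such that $P'\le1/100$ on $[1/4,1]$. With a dot denoting $\rho\,\partial_\rho$, every profile satisfies
\begin{equation}\label{ode}
\dot q=q(1-pq),\qquad\dot Q=(1+pQ)\big((1-fH_\sigma/b)\,q-Q\big).
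\end{equation}

\emph{Step 1: Static profiles.} Let $f_*$ solve $H_\sigma=0$ with $f_*(0)=1$ and $f_*'(0)=0$. Its orbit leaves the origin along $q=2Q$. We check that it stays in the triangle
\[
Q\le q\le\min\{3Q,(3+Q)/4\}.
\]
On $q=Q$ we have $\dot Q=0<\dot q$. On $q=3Q$ we have $\dot q\le3Q<3\dot Q$. On the third side write $q=1-e$ and $Q=1-4e$ with $0<e\le2/11$. There $1-p\le0.04e$, so
\[
\dot q\le1.04\,e(1-e)<\tfrac34e(2-4.04e)\le\dot Q/4 .
\]
In the triangle $q$ and $Q$ increase, so the orbit converges to $(1,1)$. The linearization at this point has trace $-3$ and determinant $2+2P'(1)$, so it is a sink.

In the triangle we also have $\dot Q\le\frac32(1-Q)$. Therefore $1-q\ge(1-Q)/4\ge c\rho^{-3/2}$ for $\rho\ge1$, and
\begin{equation}\label{J}
J\coloneqq f_*-\rho f_*'=f_*(1-pq)\ge c(1+\rho)^{-1/2}.
\end{equation}
All dilates of $f_*$ are static, so $J$ solves the linearization of \eqref{rad} at $f_*$.

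Now consider smooth positive profiles with $f_\rho(0)=0$ and $\sup|fH_\sigma|$ small. Their orbits stay uniformly close to that of $f_*$. This follows from continuous dependence while $\rho/f(0)$ is bounded, and from the stability of the sink afterwards. Hence
\begin{equation}\label{shape}
0\le f_\rho\le2,\qquad f\ge\rho/2 .
\end{equation}
Moreover, as $\sup|fH_\sigma|\to0$, every limit of such profiles is a dilate of $f_*$ or the cone $f=\rho$.

\emph{Step 2: A slow flow.} Let $\zeta$ be smooth and convex, with $\zeta=0$ for $t\le0$ and $0<\zeta'\le1$ for $t>0$. Solve \eqref{rad} for $\rho\le1$, with $f=f_*$ for $t\le0$ and $f(1,t)=f_*(1)-\delta^2\zeta(t)$. Let $T$ be the maximal time of smooth existence. The function $v=-f_t$ solves the linearized equation, whose zeroth order coefficient is positive. So $v>0$ for $t>0$, and $v$ is bounded away from zero after any positive time. We claim that for small $\delta$
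\begin{equation}\label{slow}
v<\delta f^{-3/4}\qquad\text{for }t<T .
\end{equation}

Otherwise, along a sequence $\delta\to0$, equality occurs for the first time at some $(\rho_\delta,t_\delta)$. Up to that time $0\le fH_\sigma\le fv\le C\delta$, and these bounds are scale invariant. Rescale parabolically about $(0,t_\delta)$ at the scale $\lambda=f(\rho_\delta,t_\delta)$. By Step 1, a subsequence converges for $t\le0$ to a static profile $f_\infty$, which is a dilate of $f_*$ or the cone. By \eqref{shape} and parabolic estimates the convergence is smooth where $f_\infty>0$.

The functions $\lambda^{3/4}v/\delta$ converge to a solution $w$ of the linearized equation at $f_\infty$. It satisfies $0\le w\le f_\infty^{-3/4}$ for $t\le0$, and the upper bound is attained at a point at time $0$. If the limit domain has a lateral boundary, then $w$ vanishes on it.

Suppose that $f_\infty$ is a dilate of $f_*$, and dilate $J$ accordingly. The quotient $w/J$ solves a parabolic equation without zeroth order term. By \eqref{J} it tends to $0$ as $\rho\to\infty$, uniformly in $t$. So a limit of time translates attains a positive maximum in the interior and is not constant. This contradicts the strong maximum principle.

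Suppose that $f_\infty=\rho$. Since $b(1)/\phi''(1)=2P'(1)$, the equation for $w$ is
\[
w_t=\sqrt2\,\phi''(1)\big(w_{\rho\rho}+2w_\rho/\rho+2P'(1)\,w/\rho^2\big).
\]
For $\rho^{-3/4}$ the bracket equals $(2P'(1)-3/16)\rho^{-11/4}<0$. So $\rho^{-3/4}$ is a strict supersolution, and $w$ cannot touch it. This proves \eqref{slow}.

Consequently \eqref{shape} holds for all $t<T$. Since $f(1,t)\ge1/2$, the time $T$ is finite. The solution continues as long as $f(0,t)$ stays away from zero, so $f(0,t)\to0$ as $t\uparrow T$. Integrating \eqref{slow} gives
\begin{equation}\label{rate}
f(0,t)^{7/4}\le2\delta\,(T-t).
\end{equation}
At a point of the surface with $x=0$, an interior tangent ball has radius at most $f(0,t)$, while $f(0,t)H_\sigma\le\delta f(0,t)^{1/4}\to0$. So the flow is not noncollapsed.

\emph{Step 3: The arrival time.} Let $B$ be the ball about $0\in\R^4$ of radius $r<\min\{1,f(0,T/2)\}$, and let $E=B\cap\{|y|<f(|x|,T)\}$. On $B\setminus E$ define $u$ by $f(|x|,u)=|y|$. This function is continuous, and it is a classical solution of \eqref{pde} where $u<T$.

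For $T/2<t<T$, the function $\psi=f(|x|,t)-|y|$ satisfies $-a(D\psi):D^2\psi\ge v\ge c>0$ in $E\setminus\{y=0\}$ by \eqref{rad}. It has no test functions from below on $\{y=0\}$. Letting $t\uparrow T$, we see that for large $C$
\[
C\min\{f(|x|,T)-|y|,\ r^2-|x|^2-|y|^2\}
\]
is a supersolution in $E$ that vanishes on $\partial E$. The function $0$ is a subsolution. Comparison holds for \eqref{pde}: multiply the subsolution by a constant less than $1$ and double the variables as in Lemma~\ref{om}. Perron's method \cite{CGG,CIL} thus gives a solution $\tilde u\in C(\overline E)$ with zero boundary values, and $\tilde u>0$ in $E$. Set $u=T+\tilde u$ in $E$.

It remains to check the equation on $\{u=T\}$. This set lies in the closure of $\{u<T\}$. In $\{u<T\}$, for each $\kappa>0$, the function $u-\kappa/(T-u)$ is a subsolution and $u+\kappa/(T-u)$ is a supersolution, because $a(p)p=0$. As $\kappa\to0$, a strict contact point of a test function with $u$ at level $T$ is a limit of contact points with these functions inside $\{u<T\}$. So $u$ is a solution in $B$.

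Finally, \eqref{rate} gives $u(0,y)+u(0,-y)-2u(0,0)\le-|y|^{7/4}/\delta$. Hence $u\notin C^{1,\beta}$ for $\beta>3/4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica \textbf{14} (1974), 429--444.

\bibitem{And} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem{ADMS} C. A. Antonini, A. De Rosa, M. Morini, and S. Stuvard, \emph{Elliptic regularization for anisotropic mean curvature flow}, arXiv:2611.27789.

\bibitem{CMP} A. Chambolle, M. Morini, and M. Ponsiglione, \emph{Existence and uniqueness for a crystalline mean curvature flow}, Comm. Pure Appl. Math. \textbf{70} (2017), 1084--1114.

\bibitem{CN} A. Chambolle and M. Novaga, \emph{Anisotropic and crystalline mean curvature flow of mean-convex sets}, arXiv:2004.00270.

\bibitem{CGG} Y.-G. Chen, Y. Giga, and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. \textbf{33} (1991), 749--786.

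\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Differentiability of the arrival time}, Comm. Pure Appl. Math. \textbf{69} (2016), 2349--2363.

\bibitem{CIL} M. G. Crandall, H. Ishii, and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{DL} G. De Philippis and T. Laux, \emph{Implicit time discretization for the mean curvature flow of mean convex sets}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020), 911--930.

\bibitem{DFT} A. De Rosa, B. Firester, and R. Tsiamis, \emph{Regularity of varifolds with bounded anisotropic first variation}, arXiv:2609.20459.

\bibitem{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. \textbf{33} (1991), 635--681.

\bibitem{FS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

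\bibitem{FL} J. Fuchs and T. Laux, \emph{Strong convergence of the thresholding scheme for the mean curvature flow of mean convex sets}, arXiv:2201.00413.

\bibitem{Geh} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. \textbf{130} (1973), 265--277.

\bibitem{GS} K. Grove and K. Shiohama, \emph{A generalized sphere theorem}, Ann. of Math. \textbf{106} (1977), 201--211.

\bibitem{HK} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. \textbf{70} (2017), 511--546.

\bibitem{HS} G. Huisken and C. Sinestrari, \emph{Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. \textbf{183} (1999), 45--70.

\bibitem{Lie} G. M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

\bibitem{MS} J. Metzger and F. Schulze, \emph{No mass drop for mean curvature flow of mean convex hypersurfaces}, Duke Math. J. \textbf{142} (2008), 283--312.

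\bibitem{MY} C. Mooney and Y. Yang, \emph{The anisotropic Bernstein problem}, Invent. Math. \textbf{235} (2024), 211--232.

\bibitem{Mor} F. Morgan, \emph{The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. \textbf{289} (1991), 341--354.

\bibitem{Sav} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{SW} W. Sheng and X.-J. Wang, \emph{Singularity profile in the mean curvature flow}, Methods Appl. Anal. \textbf{16} (2009), 139--155.

\bibitem{Vel} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{21} (1994), 595--628.

\bibitem{Wan} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. \textbf{62} (2013), 671--697.

\bibitem{W1} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{13} (2000), 665--695.

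\bibitem{W2} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{16} (2003), 123--138.

\end{thebibliography}
\end{document}
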